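# The stable homology of spaces of Morse functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morse functions on a compact manifold do not satisfy the h-principle. We prove that, in every dimension $n\ge2$, they satisfy a homological h-principle after stabilization by cancelling pairs of critical points. For surfaces we also prove homological stability with a linear range. Consequently, in a range of degrees, the space of Morse functions on a closed orientable surface has the integral homology of a labelled configuration space. For the sphere we compute all the stable Betti numbers.

## 1. Introduction

Let $M$ be a compact connected manifold of dimension $n\ge 2$, and let $f_0$ be a Morse function with no critical points on $\partial M$. Let $F(M)$ be the space of Morse functions with the same 2-jet as $f_0$ along $\partial M$, in the $C^\infty$ topology. It is the disjoint union of the spaces $F_c(M)$, where $c=(c_0,\dots,c_n)$ counts the critical points of each index. For a closed surface $S$ we write $F_{p,q,r}(S)$, so that $p-q+r=\chi(S)$.

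A *formal Morse function* is a continuous section of $J^2(M,\mathbb R)$ whose values are regular jets or nondegenerate critical jets. Let $\Gamma(M)$ be the space of those that agree with $j^2f_0$ on $\partial M$. The counts $c_i$ extend to locally constant functions on $\Gamma(M)$: take $(-1)^i$ times the total Poincaré–Hopf index of the 1-form part, over the zeros where the Hessian part has index $i$. This gives jet maps
$$j^2\colon F_c(M)\to\Gamma_c(M).$$

### Previous results

The spaces $F_{p,q,r}(S)$ are connected, by a theorem of Matveev (see [K1]) and Sharko. For orientable $S$, with more than $\chi(S)$ critical points labelled, Kudryavtseva [K2] proved that $F_{p,q,r}(S)\simeq \mathrm{Diff}_0(S)\times\widetilde{\mathbb K}$, where $\widetilde{\mathbb K}$ is her complex of framed Morse functions. For the sphere she computed the Euler characteristic of $\widetilde{\mathbb K}$ and bounded its Betti numbers [K3]. Such models were extended to other singularities in [K4]. Maksymenko [Ma] studied the homotopy types of individual diffeomorphism orbits. These results do not compute the homology of $F_{p,q,r}(S)$ in general.

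In arbitrary dimension, the jet map is a weak equivalence on open manifolds (Gromov [Gr]). On compact manifolds, an h-principle holds when the forbidden jets have codimension at least $n+2$, for example when birth–death points are allowed. This is due, in various forms, to Igusa [Ig], Vassiliev [Va], Eliashberg–Mishachev [EM2] and Kupers [Ku].

For Morse functions the codimension is $n+1$, and the h-principle fails. Chenciner and Laudenbach [CL] point out that $j^2$ need be neither surjective nor injective on $\pi_0$, because of the Morse inequalities and pseudo-isotopy theory.

### New results

Inserting a cancelling pair of indices $i-1,i$ near a base point defines stabilization maps $\sigma_1,\dots,\sigma_n$ (see §2). Homology is integral unless stated otherwise.

**Theorem A (stable h-principle).** *If $\partial M\ne\emptyset$, the jet map induces an isomorphism*
$$\varinjlim_c H_*(F_c(M))\ \cong\ \varinjlim_c H_*(\Gamma_c(M)),$$
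*and all maps in the right-hand system are isomorphisms. The same holds for closed $M$ if a regular 1-jet is prescribed at one point.*

There is no hypothesis on $\pi_1M$, and dimensions 3 and 4 are included. For $M=D^n$ with $f_0$ linear, Lemma 8 identifies the limit with the homology of
$$\Omega^n_0\Big(\bigvee_{i=1}^n S^n\wedge \mathrm{Gr}_i(\mathbb R^n)_+\Big).$$

For surfaces we can remove both the limit and the base point. Call a map *homologically $k$-connected* if its relative homology vanishes in degrees $\le k$. Equivalently, it is an isomorphism on $H_i$ for $i<k$ and onto on $H_k$.

Let $C_{q,r}(S)$ be the space of configurations of $q+r$ distinct points of $S$, consisting of $q$ unordered points that each carry a tangent line and $r$ further unordered points. Define
$$\mathrm{crit}\colon F_{p,q,r}(S)\to C_{q,r}(S)$$
by recording the maxima, and the saddles with the negative eigenlines of their Hessians for a fixed metric. The minima are forgotten.

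**Theorem B.** *Let $S$ be a closed connected surface, and let $\min(p,r)\ge 5k+3$.*

1. *The map $j^2\colon F_{p,q,r}(S)\to\Gamma_{p,q,r}(S)$ is homologically $k$-connected.*
2. *If $S$ is orientable, so is $\mathrm{crit}\colon F_{p,q,r}(S)\to C_{q,r}(S)$.*

In genus at least 2 no labels are needed in [K2], and $\widetilde{\mathbb K}\simeq F_{p,q,r}(S)$. So Theorem B also identifies the homology of Kudryavtseva's complex in this range.

**Theorem C.** *Define integers $l_1,l_2,\ldots=2,4,4,7,16,34,\dots$ by*
$$\frac{\prod_{i\text{ odd}}(1+t^i)^{l_i}}{\prod_{i\text{ even}}(1-t^i)^{l_i}}=\frac1{1-2t-t^2}.$$
*If $\min(p,r)\ge5k+8$, the $k$-th Betti number of $F_{p,q,r}(S^2)$ is the coefficient of $t^k$ in*
$$\frac{(1+t^3)(1-2t-t^2)}{1-t^2}\cdot\frac{\prod_{i\text{ odd}}(1+t^i)^{l_{i+1}}}{\prod_{i\text{ even}}(1-t^i)^{l_{i+1}}}=1+2t+2t^2+6t^3+19t^4+46t^5+\cdots.$$
*All products run over positive $i$.*

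I do not claim that the constant 5 is optimal, or that there is a uniform stable range when $n\ge3$.

The proof of Theorem A follows the homology fibration strategy of McDuff and Segal [Mc, MS]. It is related to Kupers's criterion [Ku], which requires gluing on a collar to be invertible. For Morse functions, this gluing becomes invertible after stabilization. The proof of stability uses Quillen's resolution method, in the form of [GRW], with a resolution by forests of gradient lines.

## 2. Tools

Homology is carried by compact sets. We therefore often define an operation only on compact families, with auxiliary parameters chosen small enough.

### 2.1. Jets and germs

Suppose all functions $f$ in a compact family of Morse functions have the same 2-jet as $g$ along a compact submanifold. Multiply $f-g$ by a standard cutoff that vanishes within distance $\delta$ of the submanifold and equals 1 beyond distance $2\delta$. Since $f-g=O(\mathrm{dist}^3)$, the change is $C^2$-small for small $\delta$, so the linear homotopy stays Morse.

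Thus prescribing 2-jets and prescribing germs give the same homotopy and homology groups, where for germs we take the direct limit over neighbourhoods. The same holds for formal Morse functions. At a regular point it suffices to prescribe the 1-jet.

### 2.2. Cancelling pairs

Let $(z,y)\in\mathbb R\times\mathbb R^{n-1}$. Let $\theta_i(y)$ be a sum of signed squares of index $i-1$, and let $\omega$ be a compactly supported radial cutoff equal to 1 near $0$. For a small fixed $\delta>0$ put
$$w=z^3+\delta z+\theta_i(y),\qquad \beta_i=-2\delta\omega z.$$
Then $(w,y)$ are global coordinates on $\mathbb R^n$. The function $w+\beta_i$ is Morse with exactly two critical points, of indices $i-1$ and $i$. This is the standard model of a birth. From now on we use the coordinates $(w,y)$, and we set $\beta_i^\eta(x)=\eta\beta_i(x/\eta)$.

Take a regular point of a Morse function $f$, and a chart centred there in which $df_0=dw$ at the origin. As $\eta\to0$, the function $(f(\eta x)-f(0))/\eta$ converges to $w$ in $C^2$ on compact sets. So for small $\eta$ the function $f+\beta_i^\eta$ is Morse, with exactly two new critical points. We call this an *insertion of type $i$*. A translate of $\beta_i$ may be used instead of $\beta_i$.

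**Lemma 1.** *Let $W$ be compact and connected, of dimension $n\ge2$. Consider Morse functions on $W$ with a fixed germ along $\partial W$, up to homotopy through such functions. Insertions define commuting operations on the set of classes. Any two classes become equal after suitable insertions in each.*

*Proof.* The set of regular points is connected. The admissible charts at a regular point form two components. These are exchanged by a reflection in a $y$-coordinate, which preserves $\beta_i$. So the class of an insertion does not depend on the choices. Insertions commute because they can be given disjoint supports.

A generic path between two of the functions is Morse except for finitely many births and deaths, with normal form $z^3-tz+\theta_i(y)$. By Cerf's lemma on elementary birth paths [Ce, Ch. III, §1], crossing one of these is, up to Morse homotopy, an insertion or the reverse of one. The last assertion now follows from commutativity. ∎

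### 2.3. Stable homology

Suppose a regular 1-jet is prescribed at a base point $x_0$, possibly on $\partial M$. Fix a chart at $x_0$ as above. Translate the $\beta_i$ so that their supports lie in disjoint open cones pointing into the interior of $M$. Put
$$\sigma_if=f+\beta_i^{\eta(f)},$$
where $\eta$ is a sufficiently small positive continuous function. The $\sigma_i$ commute up to homotopy, and $\sigma_i$ raises $c_{i-1}$ and $c_i$ by one.

Adding $j^2\beta_i^\eta$ defines compatible maps on formal Morse functions. These are weak equivalences. Indeed, let $Y$ be the space of Morse 2-jets at a point. After sections are made constant near $x_0$, the map $\sigma_i$ glues in a fixed element of $\pi_n(Y)$, and this element has an inverse.

For a space $X$ with such stabilizations, put
$$H^{\rm st}_*(X)=H_*(X)\big/\textstyle\sum_i(\sigma_i-1)H_*(X).$$
The counts lie in an affine lattice $L=\{c:\sum(-1)^ic_i=\text{const}\}$. The shifts by the $\sigma_i$ generate a free transitive action of $\mathbb Z^n$ on $L$. Hence $H_*^{\rm st}(X)=\varinjlim_cH_*(X_c)$. In particular, passing to stable homology preserves $L$-graded exact sequences and spectral sequences.

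### 2.4. Families of open sets

Let $K\subset\mathbb R^m$ be a finite union of closed boxes, let $V$ be a space, and let $E\subset K\times V$ be open, with fibres $E_y\subset V$. Let $h_*$ denote either $H_*$ or $H_*^{\rm st}$. In the second case we assume that $E$ has a locally constant count in $L$, and that its stabilizations act through the factor $V$ as in §2.3.

**Lemma 2.**

(a) *Suppose $K$ is a box. Suppose there are isomorphisms $h_*(E_y)\cong G_*$ such that each cycle in a fibre represents the same element of $G_*$ in all sufficiently near fibres. Then $h_*(E_y)\to h_*(E)$ is an isomorphism.*

(b) *Let $E'\subset K\times V'$ be another such family, and let $E'\to E$ be induced by a map $V'\to V$ respecting the structure. If $h_i(E_y,E'_y)=0$ for all $y$ and all $i\le k$, then $h_i(E,E')=0$ for $i\le k$.*

*Proof.* For compact $e\subset K$ put $E[e]=\bigcap_{y\in e}E_y$. Every compact subset of $E_y$ lies in $E[e]$ for some neighbourhood $e$ of $y$. Therefore
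$$h_*(E_y)=\varinjlim_{e}h_*(E[e]),\tag{1}$$
where $e$ runs over these neighbourhoods.

For a rectangular subdivision $\tau$ of $K$, form a space $E^\tau$ by attaching $e\times E[e]$ along $\partial e\times E[e]$ for each closed cell $e$. Every map from a compact space to $E$ lifts uniquely to $E^\tau$ when $\tau$ is fine enough. The skeletal filtrations thus give a spectral sequence with first page
$$\varinjlim_\tau\bigoplus_{\dim e=j}h_i(E[e])\ \Longrightarrow\ h_{i+j}(E).$$

In case (a), the composite $h_i(E[e])\to h_i(E_y)\cong G_i$ does not depend on $y\in e$. We obtain a chain map from the first page to the direct limit of the cellular chain complexes $C_*(\tau;G_i)$. By (1) and compactness, every element of the target lifts after subdivision, and every element of the kernel dies after subdivision. So the second page is $H_j(K;G_i)$. Taking $y$ to be a vertex proves (a).

In case (b), the relative version of the same argument shows that the first page vanishes for $i\le k$. ∎

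## 3. Proof of Theorem A

Suppose first that $\partial M\neq\emptyset$. Let $\Sigma$ be the boundary component containing $x_0$, and put $\Lambda=(\partial M\setminus\Sigma)\cup\{x_0\}$.

**Step 1: $\Gamma(M)$ is a homotopy fibre.** Let $E$ be the space of Morse functions on $M$ with the same 2-jet as $f_0$ on $\Lambda$. Nondegenerate critical points on $\Sigma$ are allowed. Let $B$ be the space of 2-jets of functions along $\Sigma$ that are everywhere Morse and agree with $j^2f_0$ at $x_0$. The restriction $E\to B$ has fibre $F(M)$ over $b_0=j^2f_0|_\Sigma$. Its formal analogue $E^f\to B^f$ is a fibration with fibre $\Gamma(M)$.

We use the relative parametric form of Gromov's theorem ([Gr]; [EM1, §7.2]). It says that an open diffeomorphism-invariant differential relation on a manifold $W$ satisfies the parametric h-principle relative to a closed set $\Lambda$, provided that every component of $W\setminus\Lambda$ has an exit to infinity.

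Apply this to open collar thickenings of $(M,\Lambda)$ and of $(\Sigma,x_0)$, and let the thickness tend to zero. Together with §2.1, it shows that $E\to E^f$ and $B\to B^f$ are weak equivalences. Hence the homotopy fibre $\Phi$ of $E\to B$ is weakly equivalent to $\Gamma(M)$, compatibly with the $\sigma_i$. In particular $\Phi$ inherits a count in $L$. It remains to prove that $H_*^{\rm st}(\Phi,F(M))=0$.

Choose a continuous affine map $b\mapsto s(b)$ that extends boundary jets to functions, has $s(b_0)=f_0$, and changes $f_0$ only near $\Sigma$. Let $V$ be the space of functions with zero 2-jet on $\partial M$. The fibre of $E$ over $b$ is
$$E_b=\{u\in V: s(b)+u\text{ is Morse}\}.$$
So $\Phi$ is an open subset of $P\times V$, where $P$ is the contractible space of paths in $B$ starting at $b_0$.

**Step 2: the groups $H_*^{\rm st}(E_b)$ are canonically isomorphic.** Let $C$ be a closed collar of $\Sigma$, and let $g$ be a Morse function on $C$ with jet $b$ along $\Sigma$. Let $\zeta$ be a cycle of Morse functions on the complement of $C$, all extending $g$ with one fixed germ along the inner boundary of $C$. Write $\zeta\cup g$ for the resulting cycle in $E_b$. By §2.1, every homology class has this form, with $g=s(b)|_C$ and $C$ thin.

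Lemma 1 applied to $C$, together with §2.1, gives:

$(*)$ The class $[\zeta\cup g]\in H_*^{\rm st}(E_b)$ is unchanged if $g$ is replaced by another Morse function with the same inner germ and the same jet along $\Sigma$.

Given $b'\in B$, choose a Morse function $g'$ on $C$ with the same inner germ as $g$ and with jet $b'$ along $\Sigma$. It exists by the relative density of Morse functions. Put
$$T_{b,b'}[\zeta\cup g]=[\zeta\cup g']\in H_*^{\rm st}(E_{b'}).\tag{2}$$

First use this formula only for $g=s(b)|_C$. By $(*)$ it does not depend on $g'$. It is compatible with making $C$ thinner, since a replacement in a thinner collar is also a replacement in $C$. So it defines a homomorphism on $H_*(E_b)$.

Any $g$ can be deformed to equal $s(b)$ near $\Sigma$, so by $(*)$ formula (2) then holds for every $g$. Applying it to $\sigma_ig$ shows that $T_{b,b'}\sigma_i=T_{b,b'}$. Thus $T_{b,b'}$ descends to $H_*^{\rm st}(E_b)$. Formula (2) also gives $T_{b,b}=1$ and $T_{b',b''}T_{b,b'}=T_{b,b''}$.

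**Step 3: local constancy.** Let $\zeta$ be a cycle in $E_b\subset V$. We claim that for $b'$ near $b$, the same cycle represents $T_{b,b'}[\zeta]$ in $E_{b'}$.

A homology in $E_b$ persists in nearby fibres. So we may assume that all $u$ occurring in $\zeta$ vanish near a collar $C$. Let $\chi$ be a cutoff equal to 1 near $\Sigma$ and supported in $C$, away from its inner boundary. For $b'$ near $b$, all the functions
$$s(b)+u+\big(\chi+t(1-\chi)\big)\big(s(b')-s(b)\big),\qquad 0\le t\le1,$$
are Morse and have jet $b'$ along $\Sigma$. At $t=0$ they represent $T_{b,b'}[\zeta]$. At $t=1$ they form the cycle $\zeta$ in $E_{b'}$. This proves the claim.

**Step 4: conclusion.** A class in $H_*(\Phi,F(M))$ is carried by a map from a finite simplicial pair $(Z,Z_0)$. Embed the finite complex $Z/Z_0$ in a box $K$. Since $P$ is contractible, the induced map $Z/Z_0\to P$ extends over $K$.

The class therefore comes from $H_*(\Phi_K,F(M))$, where $\Phi_K\subset K\times V$ is the pullback of $\Phi$. Since $K$ is compact, the size $\eta$ of the stabilizations can be chosen to depend only on $u\in V$. By Steps 2 and 3, Lemma 2(a) applies and gives $H_*^{\rm st}(\Phi_K,F(M))=0$. This proves Theorem A when $\partial M\ne\emptyset$.

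The closed case is the case $j=0$ of the following statement.

**Proposition 3.** *Let $M$ be closed, and let $x_0,\dots,x_j$ be distinct points. Let $F^\circ$ and $\Gamma^\circ$ be the spaces of genuine and formal Morse functions that have a prescribed regular 1-jet at $x_0$ and are regular at $x_1,\dots,x_j$. Then $H_*^{\rm st}(F^\circ)\to H_*^{\rm st}(\Gamma^\circ)$ is an isomorphism.*

*Proof.* First prescribe the 2-jets at all the $x_i$. By §2.1, the homology groups are then direct limits of those for $M$ with small balls around the $x_i$ removed. In the limit, stabilization at the boundary of the ball around $x_0$ agrees with stabilization at $x_0$, by sliding the insertion point. So the case already proved applies.

Now let the 2-jets vary. They range over an open subset of a finite-dimensional affine space, which is exhausted by finite unions of boxes. An affine extension of jets to functions puts us in the situation of Lemma 2(b), which completes the proof. ∎

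## 4. Homological stability on surfaces

Let $S$ be a closed connected surface. Fix a coordinate disc $D=\{w^2+y^2\le1\}$ with centre $x_0$, the half-disc $R=D\cap\{y\ge0\}$, and a metric that is Euclidean on $D$. In this section the number of maxima is fixed and omitted from the notation.

### 4.1. Gradient-like vector fields

A Morse function $f$ is a *Lyapunov function* for a vector field $v$ if:

- the zeros of $v$ are exactly the critical points of $f$;
- $df(v)$ is positive elsewhere, and has nondegenerate minima at these points.

Minima, saddles and maxima of $f$ are then sources, saddles and sinks of $v$. The condition is convex in $f$, convex in $v$, and open when the zero set is fixed.

A *marking* is a finite set $A\subset S\setminus D$ with a type assigned to each point: regular, source, saddle or sink. Let $\mathcal V_p(A)$ be the space of pairs $(v,\epsilon)$, with $0<\epsilon\le1$, such that:

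- $v$ has $p$ sources, and has the assigned type at each point of $A$;
- $v=\partial_w$ on $\epsilon R$;
- $v$ has a Lyapunov function $f$ that equals $w$ on $\epsilon R$.

Let $\mathcal P_p(A)$ be the corresponding space of triples $(f,v,\epsilon)$.

Forgetting $f$ is a map with convex fibres. It has local sections: transport $f$ by a diffeomorphism near the identity that follows the zeros and dilates $\epsilon R$, then rescale. By a partition of unity, it is a homotopy equivalence over every subspace of $\mathcal V_p(A)$. We pass freely between the two models.

Forgetting $v$ is also a homotopy equivalence, with section $v=\nabla f$. So by §2.1, if all points of $A$ are regular, $\mathcal V_p(A)$ is weakly equivalent to the part of $F^\circ$ with the given counts.

Let $N\subset S\setminus D$ be a finite union of disjoint closed discs. We need two facts.

**(G) Gluing.** Suppose $v$ points outward across a collar $\partial N\times[-2\delta,2\delta]$ disjoint from $D$. Suppose it has a Lyapunov function on each side of $\partial N\times(-\delta,\delta)$. Then it has a global Lyapunov function that is unchanged on $D$.

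To see this, extend the given functions arbitrarily across the middle. Then add a large multiple of a nondecreasing function of the collar coordinate, which has positive derivative on $[-\delta,\delta]$, is constant near the inner end and is zero near the outer end.

**(R) Radial form.** Suppose the discs of $N$ are coordinate discs centred at marked sources and contain no other marked points. Let $\mathcal O_p(A,N)\subset\mathcal V_p(A)$ consist of the fields equal to the radial Euler field on $N$. This inclusion is a weak equivalence.

Indeed, near a nondegenerate minimum every function is Lyapunov for the radial field. So a compact family can be made radial near the centres by linear interpolation. An isotopy extending the radial flow then expands these small discs over $N$. Both deformations preserve $\mathcal O_p(A,N)$.

### 4.2. Stabilization

At a regular point $x$, a pair $(f,v)$ determines a chart. Its first coordinate is $w=f-f(x)$. Its second coordinate $y$ is constant along trajectories and is arclength on the level curve through $x$. In this chart $v=\lambda\partial_w$ with $\lambda>0$. *Insertion at $x$* replaces $(f,v)$ by
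$$\big(f+\beta_1^\eta,\ \lambda\nabla(w+\beta_1^\eta)\big),$$
using the Euclidean gradient of the chart. The sign of $y$ is irrelevant, because $\beta_1$ is even in $y$.

Define an embedding $\sigma\colon\mathcal V_p(A)\to\mathcal V_{p+1}(A)$ as follows. Insert at $(0,3\epsilon/4)$ with size $\eta_0\epsilon$, and replace $\epsilon$ by $\epsilon/2$. Here $\eta_0$ is a constant so small that the insertion is supported in $\epsilon R\setminus\frac\epsilon2R$. This map corresponds to $\sigma_1$. Regard it as an inclusion and put
$$Q_k(A,p)=H_k(\mathcal V_{p+1}(A),\mathcal V_p(A)).$$

**Theorem 4.** *If $p-|A|\ge5k+3$, then $Q_k(A,p)=0$.*

On compact families there is a second stabilization $\sigma'$, given by insertion at $(0,-t)$ for small $t>0$. It is supported away from $R$, so it commutes with $\sigma$ and induces a map $\sigma'\colon Q_k(A,p-1)\to Q_k(A,p)$.

**Lemma 5.** *The composite $\sigma'\sigma'\colon Q_k(A,p-2)\to Q_k(A,p)$ is zero.*

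*Proof.* On absolute homology $\sigma'=\sigma$: decrease $\epsilon$, and slide the insertion point around $x_0$ inside a disc containing no zeros. So a relative class $a$ satisfies $\partial\sigma'a=\sigma\partial a=0$. Hence $\sigma'a$ is the image of an absolute class $u$. Then $\sigma'\sigma'a$ is the image of $\sigma u$ in relative homology, which is zero. ∎

We will prove Theorem 4 by showing that $\sigma'$ is also surjective in a range.

### 4.3. Resolution by forests

Call a saddle of $v$ *clean* if both of its incoming separatrices start at sources. This is an open condition. The closure of the union of these two separatrices is then an *edge*.

Define a graph $\mathcal G(v)$ as follows. Its vertices are the sources, with all marked sources identified to one vertex. Its edges are those edges that contain neither $x_0$ nor any marked point other than a source. A forest in $\mathcal G(v)$ is thus an embedded forest in $S$ with at most one marked source in each tree.

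Let $\bar X_j(p)$ be the space of points $(v,\epsilon)\in\mathcal V_p(A)$ together with a $(j+1)$-tuple of edges of $\mathcal G(v)$ that form a forest. Repetitions are allowed. Deleting entries makes $\bar X_\bullet(p)$ a semisimplicial space, and each map $\bar X_j(p)\to\mathcal V_p(A)$ is a local homeomorphism.

Let $X_j(p)\subset\bar X_j(p)$ be the subspace where the chosen edges miss $D$. Then $\sigma$ induces a map $X_\bullet(p)\to X_\bullet(p+1)$.

**Lemma 6.** *If $p-|A|\ge2m+3$, then $|X_\bullet(p)|\to\mathcal V_p(A)$ is homologically $m$-connected.*

*Proof.* In a compact family in $\bar X_j$, the chosen edges miss a fixed small disc around $x_0$. Expand this disc over $D$ by an isotopy that extends the radial flow on $D$ and fixes $A$. Rescale $v$ by constants so that it remains $\partial_w$ on $\epsilon R$. This deformation preserves $X_j$ and moves the family into it. So $X_j\to\bar X_j$ is a weak equivalence, and we may work with $\bar X_\bullet$.

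*General position.* Let $\mathcal V^{\le m}$ be the open set of fields with at most $m$ saddles that are not clean. We claim that every family parametrized by a finite complex of dimension $\le m$ has arbitrarily small perturbations into $\mathcal V^{\le m}$.

This is the parametrized Kupka–Smale argument. Choose Lyapunov functions and make the family piecewise smooth. Consider the perturbations $v+\chi_\epsilon\pi(df)$, where $\pi$ is a bivector field and $\chi_\epsilon\ge0$ vanishes exactly on $\epsilon R$. They have the same zeros and the same Lyapunov functions.

Distinct saddle connections are disjoint, and each has points outside $\epsilon R$. A variation of $\pi$ supported near such a point breaks that connection at nonzero speed and does not affect the others. So the existence of $m+1$ distinct connections is a transverse condition of codimension $m+1$. By the Sard–Smale theorem, the family avoids it for generic $\pi$. Distinct saddles that are not clean give distinct connections, so the claim follows.

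Small perturbations lift to $\bar X_j$. Thus restricting to $\mathcal V^{\le m}$ gives $m$-connected inclusions into $\mathcal V_p(A)$ and into every $\bar X_j$. It suffices to prove the lemma over $\mathcal V^{\le m}$.

*The fibres.* The fibre of $|\bar X_\bullet|$ over $v$ is homotopy equivalent to the simplicial complex of forests in $\mathcal G(v)$. This is a matroid complex. It is therefore $(\rho-2)$-connected, where $\rho$ is the number of edges in a maximal forest [Bj].

To estimate $\rho$, perturb $v$ so that all saddles become clean. The old edges keep their endpoints. The graph of all edges is now the 1-skeleton of a handle decomposition of $S$, so it is connected and has rank $p-1$. We recover $\mathcal G(v)$ from it in three steps:

- delete at most $m$ edges, for the saddles that were not clean;
- delete at most one edge for $x_0$, and at most one for each marked point that is not a source;
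- identify the marked sources.

Hence $\rho\ge p-|A|-m-2\ge m+1$, and the fibres are $(m-1)$-connected.

Locally on the base the saddles can be numbered. There $\bar X_\bullet$ is a degreewise open subspace of the product of the base with a semisimplicial set, so its realization is a Serre microfibration over the base [GRW, §2.3]. A Serre microfibration with $(m-1)$-connected fibres is $m$-connected [GRW, Prop. 2.6]. The Mayer–Vietoris spectral sequence gives the global statement. ∎

### 4.4. Collapsing a forest

Given a point of $X_j(p)$, let $T\subset S$ be the union of the chosen edges. An *isolating neighbourhood* of $T$ is a neighbourhood $N$ consisting of one closed disc for each tree, such that:

- $v$ points strictly outward along $\partial N$;
- $N\setminus T$ contains no zeros and misses $D\cup A$.

Let $X_j'(p)$ be the space of points of $X_j(p)$ together with such an $N$. For a given $N$, choose coordinates on each disc, centred at its marked source if it has one. Let $A'$ be the marking obtained from $A$ by marking all the centres as sources. Then $|A'|\le|A|+j+1$.

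**Lemma 7.** *The map $X_j'(p)\to X_j(p)$ is a homotopy equivalence. Recording $N$ makes $X_j'(p)$ a fibre bundle over a base independent of $p$. Its fibre over $N$ is weakly equivalent to*
$$\coprod_{1\le m\le j+1}\mathcal I_m\times\mathcal O_{p-m}(A',N),$$
*where the spaces $\mathcal I_m$ are independent of $p$ and $\sigma$ acts only on the second factor.*

*Proof.* The forest $T$ contains the whole descending manifold of each of its zeros. Rearrangement of critical values [Mi, §4] gives a Lyapunov function for which these zeros lie below all the others. A suitable sublevel set is then built from 0- and 1-handles in the pattern of $T$, so it consists of one disc for each tree. Flowing it backwards puts it inside any given neighbourhood of $T$. Thus isolating neighbourhoods exist. They remain isolating under small changes of $v$, which gives local sections.

Every nonconstant trajectory that starts at a zero in $T$ and does not lie in $T$ crosses $\partial N$ exactly once. Averaging the crossing times makes the set of isolating neighbourhoods convex. A partition of unity now proves the first assertion.

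Local triviality follows from isotopy extension, with isotopies supported away from $D\cup A$.

In the fibre over $N$, interpolate $v$ with the radial field in a thin collar of $\partial N$. This does not affect $T$, and by (G) it stays in the fibre. So the fibre is weakly equivalent to its subspace of fields that are radial to infinite order along $\partial N$.

In this subspace, by (G), the inside and outside of $N$ can be chosen independently. Let $\mathcal I_m$ be the space of inside choices with $m$ saddles, including the tuple of edges. Filling $N$ with the radial field removes $m$ sources. This identifies the outside choices with $\mathcal O_{p-m}(A',N)$. ∎

### 4.5. Proof of Theorem 4

We use induction on $k$, for all markings at once. Put $\nu=p-|A|$. Assuming the theorem in degrees below $k$, we show:
$$\sigma'\colon Q_k(A,p-1)\to Q_k(A,p)\ \text{ is onto if }\ \nu\ge5k+2.\tag{3}$$
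For $\nu\ge5k+3$ we can apply (3) twice, and Lemma 5 then gives $Q_k(A,p)=0$.

**Step 1: reduction to one edge.** We have $\nu\ge2k+2$. Apply Lemma 6 to $p+1$ with $m=k$ and, if $k\ge1$, to $p$ with $m=k-1$. It follows that
$$H_k(|X_\bullet(p+1)|,|X_\bullet(p)|)\to Q_k(A,p)$$
is onto.

By Lemma 7, (R) and the Serre spectral sequence, $H_d(X_j(p+1),X_j(p))$ vanishes if the groups $Q_i(A',p-m)$ vanish for all $i\le d$ and all $A'$ and $m$ occurring in that lemma. For $j\ge1$,
$$p-m-|A'|\ \ge\ \nu-2(j+1)\ \ge\ 5k-2j\ \ge\ 5(k-j)+3.$$
By induction, $H_{k-j}(X_j(p+1),X_j(p))=0$ for $j\ge1$. The skeletal spectral sequence then shows that $H_k(X_0(p+1),X_0(p))\to Q_k(A,p)$ is onto.

**Step 2: reduction to one insertion.** For $j=0$, the neighbourhood $N$ is a single disc, with centre $z$. Here $p-1-|A'|\ge5k$, so $Q_i(A',p-1)=0$ for $i<k$.

Write $\mathcal O_p=\mathcal O_p(A',N)$. By the Serre spectral sequence and the Künneth theorem, $Q_k(A,p)$ is generated by the images of maps
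$$\tau\colon H_k(\mathcal O_p,\mathcal O_{p-1})\to Q_k(A,p),$$
for varying $N$. Each $\tau$ replaces the radial field on $N$ by a fixed field $v_N\in\mathcal I_1$, which has two sources and one saddle.

The field $v_N$ can be deformed to the radial field with one insertion, relative to $\partial N$ and keeping any marked source of $A$ fixed. Indeed, both fields have Lyapunov functions that are standard near $\partial N$, with two minima and one saddle. After adjusting critical values, these functions differ by a diffeomorphism of the disc that is the identity near the boundary and fixes the marked source, if there is one. Such a diffeomorphism is isotopic to the identity through diffeomorphisms of the same kind. Finally, the fields with a given Lyapunov function form a convex set.

By (G), this deformation can be performed for all fields in $\mathcal O_p$ at once, and it commutes with $\sigma$. So $\tau$ is induced by insertion at a point $a_1$ in the interior of $N\setminus\{z\}$. By convexity and (G), it does not matter which Lyapunov function on $N$ is used to define the insertion.

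**Step 3: moving the insertion to the base point.** Choose an open embedded arc $\alpha$ from $x_0$ to $z$ that misses $A$. Let it follow the negative $y$-axis in $D$ and the radius through $a_1$ in $N$. Suppressing $\epsilon$, put
$$U_p=\{(v,x)\in\mathcal O_p\times\alpha: v(x)\ne0\},\qquad Z_p=(\mathcal O_p\times\alpha)\setminus U_p.$$

A zero at $x$ can be moved by isotopies supported near $x$ and away from $R$. This has two consequences, both compatible with $\sigma$.

- The closed subset $Z_p$ has a tubular neighbourhood with trivial normal bundle of rank 2.
- The projection $Z_p\to\alpha\setminus N$ is a trivial bundle over an interval. Its fibre over a point $x\notin D$ is the disjoint union of the spaces $\mathcal O_p(A'\cup\{x\},N)$, over the three types of zero at $x$.

The relative Gysin sequence and (R) give an exact sequence
$$\bigoplus_{\text{types}}Q_{k-1}(A'\cup\{x\},p-1)\to H_k(U_p,U_{p-1})\to H_k(\mathcal O_p,\mathcal O_{p-1}).$$
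We have $p-1-|A'\cup\{x\}|\ge\nu-3\ge5(k-1)+3$. So the first term vanishes by induction, and the second map is injective.

Let $\zeta$ be a relative $k$-cycle of $(\mathcal O_p,\mathcal O_{p-1})$. Choose $a_0\in\alpha$ so close to $x_0$ that no field in $\zeta$ vanishes between $x_0$ and $a_0$. The relative cycles $\zeta\times a_0$ and $\zeta\times a_1$ in $(U_p,U_{p-1})$ have the same image, so they are homologous.

Insertion at $x$ is defined on compact families of pairs $(v,x)\in U_p$. It commutes with $\sigma$, because $\alpha$ misses $R$. Apply it to the homology just found. The result is $\tau[\zeta]=\sigma'[\zeta]$, where on the right $\zeta$ is regarded as a cycle for $Q_k(A,p-1)$.

Thus the image of every $\tau$ lies in the image of $\sigma'$. This proves (3) and Theorem 4. ∎

## 5. Proof of Theorem B

### Part 1

For $x\in S$, let $W_x\subset\Gamma_{p,q,r}(S)$ be the open set of formal Morse functions that are regular at $x$. These sets cover. Indeed, if the 1-form part vanished identically, the Hessian part would have constant index, and $p$ and $r$ could not both be nonzero.

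By the Mayer–Vietoris spectral sequence, it suffices to show that the jet map is homologically $(k-j)$-connected over each intersection $W_{x_0}\cap\dots\cap W_{x_j}$, for distinct points and $0\le j\le k$.

Both this intersection and its preimage are fibre bundles over the space of regular 1-jets at $x_0$. Local trivializations come from adding constants and applying diffeomorphisms supported near $x_0$. The fibres are the spaces $\Gamma^\circ_{p,q,r}$ and $F^\circ_{p,q,r}$ of Proposition 3.

Apply Theorem 4 with $A=\{x_1,\dots,x_j\}$, all marked regular. Since $p-j\ge5(k-j)+3$, the map $\sigma_1$ is homologically $(k-j)$-connected on $F^\circ_{p,q,r}$ and at all later stages. Replacing $f$ by $-f$ gives the same for $\sigma_2$. Hence
$$H_i(F^\circ_{p,q,r})\to H_i^{\rm st}(F^\circ)\cong H_i^{\rm st}(\Gamma^\circ)\cong H_i(\Gamma^\circ_{p,q,r})$$
is bijective for $i<k-j$ and onto for $i=k-j$. This proves part 1.

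### Part 2

The following lemma holds for all $n\ge2$. Put
$$G=\coprod_{i=1}^n\mathrm{Gr}_i(\mathbb R^n),\qquad Y'=(\mathbb R^n\times G)\cup\{\infty\}=S^n\wedge G_+.$$

**Lemma 8.** *There is an $O(n)$-equivariant map $\kappa\colon Y\to Y'$ that is a homotopy equivalence.*

*Proof.* Ignore the value of the jet, and write $\xi$ for its gradient and $h$ for its Hessian. If $h$ is nondegenerate of positive index, put
$$\kappa(\xi,h)=\big(h^{-1}\xi/|\det h|,\ \text{negative eigenspace of }h\big).$$
Otherwise put $\kappa(\xi,h)=\infty$. This map is continuous, because $\xi\ne0$ wherever $h$ degenerates.

The preimage $Z$ of $0\times G$ consists of the critical jets of positive index. The map $Z\to G$ is a homotopy equivalence, and $\kappa$ is an isomorphism on normal bundles. The complement $Y'\setminus(0\times G)$ is contractible. So is $Y\setminus Z$: move $h$ linearly to the identity, then move $\xi$ to zero. By the Thom isomorphism, $\kappa$ is a homology equivalence.

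Both spaces are simply connected. For $Y$, this holds because it is equivalent to the join of $S^{n-1}$ with the space of nondegenerate forms. ∎

Now let $S$ be orientable. By Lemma 8, $\Gamma_{p,q,r}(S)$ is equivalent to the space $\Gamma'_{q,r}$ of sections of the associated $Y'$-bundle that have intersection numbers $q$ and $r$ with the two parts of $0\times G$.

McDuff's scanning map $C_{q,r}(S)\to\Gamma'_{q,r}$ assigns to a configuration the following section. On a small disc around each point, it is the rescaled radial field together with the label of that point. Elsewhere it is $\infty$.

The section $\kappa\circ j^2f$ meets $0\times G$ exactly at the saddles and maxima of $f$. At these points its labels are those of $\mathrm{crit}(f)$, and its normal derivative is a positive multiple of the identity. Linearizing near these points and pushing the rest to $\infty$ shows that
$$\kappa\circ j^2\simeq\mathrm{scan}\circ\mathrm{crit}$$
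on compact families. It therefore suffices to show that scanning is homologically $(k+1)$-connected.

We use two known facts about a connected open parallelizable surface of finite type.

- Scanning for labelled configurations becomes a homology equivalence onto the compactly supported sections after stabilizing by all components of the label space ([Mc]; [Mil, Thm. 1.1]).
- For a connected label space, adding a point to configurations of $m$ points is an isomorphism on $H_i$ for $i\le m/2$ [RW, Thm. A].

Apply the second fact to each kind of point, fibrewise over the configurations of the other kind. Together with the first fact, this shows that on such an open surface scanning is homologically $\lfloor\min(q,r)/2\rfloor$-connected.

Finally, cover $\Gamma'_{q,r}$ by the open sets of sections that miss $0\times G$ at a given point $x\in S$. They cover because $q,r>0$. Over each finite intersection, the scanning map is equivalent to that of the corresponding punctured surface. By Mayer–Vietoris, the same connectivity holds for $S$. Since $q\ge r\ge5k+3\ge2k+2$, part 2 follows. ∎

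## 6. Proof of Theorem C

In this section cohomology is rational. By Theorem B, it suffices to compute the Betti numbers of $C_{q,r}(S^2)$.

**The plane.** By the facts quoted in §5, the space $C_{q,r}(\mathbb C)$ has the homology of $\Omega_0^2Y'$ in degrees below $\lfloor\min(q,r)/2\rfloor$. Here $Y'\simeq S^2\vee S^2\vee S^3$.

The algebra $H_*(\Omega Y';\mathbb Q)$ is a tensor algebra on generators of degrees $1,1,2$, so its Hilbert series is $1/(1-2t-t^2)$. The Milnor–Moore and Poincaré–Birkhoff–Witt theorems give $\dim\pi_{i+1}(Y')\otimes\mathbb Q=l_i$. Hence $\Omega^2_0Y'$ has Poincaré series
$$\Pi(t)=\prod_{i\text{ odd}}(1+t^i)^{l_{i+1}}\prod_{i\text{ even}}(1-t^i)^{-l_{i+1}}.$$

**The sphere.** We use the weight argument of Getzler [Ge]. Put $m=q+r$. Let $a_m(t)$ be the Poincaré polynomial of the ordered configuration space $\mathrm{Conf}_m(\mathbb C)$, with coefficients in representations of the symmetric group $\mathfrak S_m$. Let $\mu_m(t)$ be the analogous polynomial for $M_{0,m}=\mathrm{Conf}_m(\mathbb P^1)/PGL_2$.

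Both varieties are complements of hyperplane arrangements, so their $H^i$ is pure of type $(i,i)$. For such a variety, of dimension $d$ and with Poincaré polynomial $a(t)$, the compactly supported Hodge–Euler characteristic is $\mathbb L^da(-1/\mathbb L)$. Here $\mathbb L$ is the class of the affine line.

Decompose $\mathrm{Conf}_m(\mathbb P^1)$ according to whether one of the points is at $\infty$. The class of $PGL_2$ is $\mathbb L^3-\mathbb L$, so additivity gives
$$(1-t^2)\,\mu_m=a_m-t\,\mathrm{Ind}_{\mathfrak S_{m-1}}^{\mathfrak S_m}a_{m-1}.\tag{4}$$

The principal bundle $\mathrm{Conf}_m(\mathbb P^1)\to M_{0,m}$ is trivial. So is the circle bundle of tangent lines at each of the $m$ points, since three points determine a Möbius coordinate. Therefore the Poincaré polynomial of $C_{q,r}(S^2)$ is that of
$$H^*(S^3)\otimes\big(H^*(M_{0,m})\otimes H^*(S^1)^{\otimes q}\big)^{\mathfrak S_q\times\mathfrak S_r}.$$

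Tensor (4) with $H^*(S^1)^{\otimes q}$ and take invariants. Writing $\Pi_{q,r}$ for the Poincaré polynomial of $C_{q,r}(\mathbb C)$, we find that the Poincaré polynomial of $C_{q,r}(S^2)$ is
$$\frac{1+t^3}{1-t^2}\Big(\Pi_{q,r}-t(1+t)\,\Pi_{q-1,r}-t\,\Pi_{q,r-1}\Big).$$
In degrees $\le k$, all three polynomials $\Pi_{q,r}$, $\Pi_{q-1,r}$ and $\Pi_{q,r-1}$ agree with $\Pi$. Substituting $\Pi$ for each of them gives the series in Theorem C. ∎
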